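\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\sR}{\mathsf R}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sT}{\mathsf T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ar}{\leftrightarrow}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\negl}{\mathrm{negl}}
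\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}

\begin{document}
\title[Spectral dimension in three dimensions]{The spectral dimension of critical Gaussian free field clusters in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alexander and Orbach proposed in 1982 that the return probability of a random walk on a critical percolation cluster decays as a power of time, and defined the spectral dimension through this power. Their value $4/3$ has been confirmed in high dimensions, by Kozma and Nachmias for bond percolation and by Ganguly and Nam for the Gaussian free field on the cable graph. On three dimensional lattices even the existence of such a power has been open.

We prove existence for the incipient infinite cluster of the cable graph Gaussian free field on $\Z^3$. The effective resistance and the chemical distance from the origin to Euclidean distance $n$ are almost surely $n^{\zeta}$ and $n^{\beta}$, up to factors $e^{O((\log\log n)^2)}$, for deterministic $\zeta$ and $\beta$. The spectral dimension equals $10/(5+2\zeta)$ and the walk dimension equals $5/2+\zeta$. The proof combines a quantitative comparison of the open paths at two different mesh sizes with concentration estimates for both metrics.
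\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In 1976 de Gennes suggested probing a percolation cluster with a random walker, his ant in the labyrinth. The most interesting labyrinth is the incipient infinite cluster (IIC), the critical cluster conditioned to be unbounded. Alexander and Orbach \cite{AO} described the walk on it by the spectral dimension $d_s$, defined by $p_{2t}(0,0)=t^{-d_s/2+o(1)}$, and conjectured that $d_s=4/3$. This raises two questions: whether there is an exponent, and what its value is.

In the mean field regime both questions are answered at once, because the exponents can be computed. Kesten \cite{Kes} treated trees, Barlow, J\'arai, Kumagai and Slade \cite{BJKS} treated oriented percolation, and Kozma and Nachmias \cite{KN} treated bond percolation in high dimensions. Below six dimensions no formula is expected, and existence becomes a problem in its own right. For planar percolation, the scaling limits of the walk and of the intrinsic metric were recently obtained in \cite{DMMY}, by methods based on conformal loop ensembles.

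The model of this article is the critical level set of the Gaussian free field (GFF) on the cable graph. Lupu \cite{Lupu} identified its sign clusters with the clusters of a loop soup, and Werner \cite{W21} predicted their geometry in each dimension. Ganguly and Nam \cite{GN} proved the Alexander--Orbach conjecture for $d>20$, and Ganguly and Jing \cite{GJ} obtained the intrinsic one-arm exponent for all $d>6$.

For $d=3,4,5$ the \emph{extrinsic} geometry is now well understood. The one-arm probability is of order $n^{1-d/2}$ \cite{CD24,DPR25}, the IIC exists \cite{CDiic,W25}, and large clusters have dimension $1+d/2$ \cite{DPR26}. Cai and Ding \cite{CD26} have shown that the clusters converge, as closed sets, to a conformally invariant limit. These results do not determine how distances and resistances \emph{inside} a cluster grow. Both depend on the connections at every scale, and the Hausdorff topology does not distinguish a connection from a near contact.

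\medskip
\emph{We show that in three dimensions the chemical distance, the effective resistance and the random walk are governed by exponents, and that these satisfy the Einstein relations.}
\medskip

To our knowledge this is the first such result for a percolation model on a three dimensional lattice.

\subsection{Models}
Let $\phi$ be the GFF on $\Z^3$ with unit conductances, extended to each edge by an independent Brownian bridge. An edge is \emph{open} if $\phi$ has no zero on it. We write $\omega$ for the graph of open edges. Its components are the \emph{clusters}, and they are all finite \cite{Lupu}.

By \cite[Theorem 3]{W25}, the law of $\phi^2$ conditioned on $0\ar x$ converges as $|x|\to\infty$. We call the limit $\P_{\rm IIC}$, and write $\cG$ for the cluster of the origin under it. Let $\sR$ and $\sD$ denote the effective resistance, with a unit resistor on each open edge, and the graph distance.

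\subsection{Main result}
Let $(S_t)$ be the simple random walk on $\cG$ started at $0$, and $p_t$ its transition probability. Let $T_n$ be its exit time from $B_n=[-n,n]^3$, and $\tau_r$ its hitting time of intrinsic distance $r$. The expectation $E$ is over the walk only.

\begin{maintheorem}\label{main}
There are constants $\zeta\in[\frac12,2]$ and $\beta\in[1\vee\zeta,2]$ such that the following hold $\P_{\rm IIC}$-almost surely. First,
\[
\sR(0,\partial B_n)=n^{\zeta}e^{O((\log\log n)^2)},\qquad \sD(0,\partial B_n)=n^{\beta}e^{O((\log\log n)^2)} .
\]
Second,
\[
\lim_{t\to\infty}\frac{\log p_{2t}(0,0)}{\log t}=-\frac5{5+2\zeta},\quad
\lim_{n\to\infty}\frac{\log ET_n}{\log n}=\frac52+\zeta,\quad
\lim_{r\to\infty}\frac{\log E\tau_r}{\log r}=\frac{5+2\zeta}{2\beta}.
\]
Third, for almost every trajectory of the walk,
\[
\lim_{n\to\infty}\frac{\log T_n}{\log n}=\frac52+\zeta,\qquad
\lim_{t\to\infty}\frac{\log|\{S_1,\dots,S_t\}|}{\log t}=\frac5{5+2\zeta}.
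\]
\end{maintheorem}

Thus $d_s$ exists and equals $10/(5+2\zeta)$. We do not compute $\zeta$ or $\beta$, and we do not prove a scaling limit for the walk. We also do not treat $d=4,5$. The main missing input there is the one-arm bound on the auxiliary networks of Section \ref{s:net}.

\subsection{Idea of proofs}
For each metric we define a scale $a(n)$, and prove that $a(Mb)/a(b)$ hardly depends on $b$. To do so we cut space into cubes of side $b$ and record which unions of cubes contain an open crossing of an annulus of radius $Mb$. This record has a coarse length, and a coarse resistance given by a combinatorial modulus in the sense of \cite{Can}. We need to know that the law of the record barely depends on $b$, and that each true metric is close to $a(b)$ times its coarse version.

\step{Change of mesh.} We pass from $\Z^3$ to $2\Z^3$ by replacing one mesoscopic cube at a time. This is Kozma's interpolation \cite{Koz}, which also inspired the proof of \cite{CD26}. We need the joint law of many crossings inside thin sets, with a polynomial rate, so we give a self-contained argument.

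If only two arms reach a cube, a formula of Lupu and Werner \cite{LW} expresses the probability that they join through electrical quantities. These are almost unchanged by the replacement. Three arms are rare enough to be summed over all cubes.

\step{Upper bounds.} Two points conditioned to be connected are joined by a Brownian path together with an independent loop soup. We define $a(n)$ from this picture as a worst case over all scales below $n$. Upper bounds then follow from independence along the path.

\step{Lower bounds.} The main difficulty is that a worst case gives high resistance only with small probability, and a current could avoid the places where it occurs. We explore the part of the cluster that is intrinsically close to a vertex. By a local modification in the spirit of \cite{AG}, we attach a highly resistant dangling end at an exposed place. It follows that the cluster sticks out of the explored set along a sizeable part of its harmonic measure.

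The average of $\phi$ against the equilibrium measure of that set is then nearly linear in its capacity. But this average is the exploration martingale of \cite{LW,DW}, whose size is the square root of the capacity. So the explored set must be small.

\subsection{Organization of the article}
Section \ref{s:pre} collects the tools. Section \ref{s:mesh} compares two meshes. Sections \ref{s:up} and \ref{s:low} contain the upper and lower bounds. Section \ref{s:exp} constructs the exponents, and Section \ref{s:rw} proves Theorem \ref{main}. A deterministic homogenization estimate is proved in the appendix.

\subsection{Notations}
We use the sup norm $|\cdot|$. The box of radius $r$ around $x$ is $B(x,r)$, the $r$-neighborhood of a set $K$ is $B(K,r)$, and $\partial$ denotes the inner vertex boundary. Constants $C,c$ may change from line to line, and $f\lesssim g$ means $f\le Cg$. Integer parts are omitted.

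Each estimate involves a large scale, say $n$, and $\la$ denotes $\log n$. A quantity is \emph{negligible}, written $\negl$, if it is $O(n^{-k})$ for every $k$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability. We intersect polynomially many such events without comment.

\section{Preliminaries}\label{s:pre}
\subsection{Networks}\label{s:net}
Let $\ell$ be even, and let $\mathcal S$ be a union of cubes $y+[0,\ell)^3$ with $y\in\ell\Z^3$. We call these cubes \emph{coarse}. The edge $\{x,x+e_i\}$ gets conductance $1$ if $x\notin\mathcal S$. If $x\in\mathcal S$, it gets conductance $4$ when the other two coordinates of $x$ are even, and is deleted otherwise. Isolated vertices are discarded. We call the result a \emph{network}. The extreme cases are $\Z^3$, and $2\Z^3$ with subdivided edges.

For conductances $c$, write $\cE_c(f,g)=\sum_ec(e)\nabla f(e)\nabla g(e)$. Let $G$ be the Green function and $G_O$ its version killed on $O$. Let $e_U$ and $\capa U$ be the equilibrium measure and the capacity of $U$.

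Every network is roughly isometric to $\Z^3$ with uniform constants. Hence, uniformly, $G(x,y)\asymp(1+|x-y|)^{-1}$, and harmonic functions satisfy the Harnack inequality and are H\"older continuous \cite{Bar}. A connected set of diameter $s$ has capacity at least $cs/\log s$, as one sees by putting equal masses on one vertex at each distance from a fixed point of the set. A walk started within distance $s$ of the set therefore hits it, before moving a distance $Cs$, with probability at least $c/\log s$.

The GFF of a network has covariance $G$ and cables of length $1/c(e)$. We write $\xi=|\phi|$. Given $\xi$, the signs of the clusters are independent and fair.

\subsection{Loop soup}
By \cite{Lupu}, the occupation field of the cable loop soup $\cL$ of intensity $1/2$, suitably normalized, has the law of $\xi^2$, and its clusters are the sign clusters. For a family $\mathcal F$ of loops and paths, $\omega(\mathcal F)$ is the graph of the edges that it covers entirely. The soup satisfies the FKG inequality. Given some of its cable clusters, the remaining loops form a soup in their complement.

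Let $X$ be the cable Brownian motion and $X_0,X_1,\dots$ its embedded lattice walk. We write $X[i,j]$ for the cable path between steps $i$ and $j$.

In a domain $\mathcal D$, let $Q^{u,v}_{\mathcal D}$ be the measure on paths obtained by starting $X$ at $u$, killing it outside $\mathcal D$, and stopping it according to its local time at $v$. On $\Z^3$, if the cables at $v$ lie in $\mathcal D$, each visit of the walk to $v$ contributes mass $1/6$. Dynkin's isomorphism \cite{LeJ} and the symmetry of the signs give, for every nonnegative function $F$ of the occupation field,
\begin{equation}\label{dynkin}
\E_{\mathcal D}\big[\xi_u\xi_v\1_{u\ar v}F\big]=\int Q^{u,v}_{\mathcal D}(d\gamma)\,\E\big[F(\cL_{\mathcal D}\cup\gamma)\big].
\end{equation}

Suppose that some cable clusters, with vertex set $O$, have been revealed. The remaining loops are dominated by the soup of loops avoiding $O$. In that soup, $\P(u\ar v)$ is the correlation of the signs of $\phi_u$ and $\phi_v$, and $\E[\xi_v\1_{u\ar v}]=\E[\phi_v\operatorname{sgn}\phi_u]$. Since $G_O(u,u)\ge c$ for $u\notin O$, we get
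\begin{equation}\label{twopt}
\E\big[(1+\xi_v)\1_{u\ar v}\mid\text{revealed clusters}\big]\lesssim G_O(u,v),\qquad u,v\notin O .
\end{equation}

\subsection{The joint law of the edges and the absolute values}
In a finite box with zero boundary values, $(\xi,\omega)$ has density proportional to
\begin{equation}\label{ES}
2^{k(\omega)}\prod_xe^{-c_x\xi_x^2/2}\prod_{e\in\omega}2\sinh J_e\prod_{e\notin\omega}e^{-J_e},\qquad J_{\{u,v\}}=c(u,v)\xi_u\xi_v .
\end{equation}
Here $k(\omega)$ is the number of clusters and $c_x$ is the total conductance at $x$. Parts (a) and (b) below persist in infinite volume, since clusters are finite. Part (c) is a form of the absolute value FKG property \cite{LO}.

\begin{lemma}\label{l:ES}
\textup{(a)} Given $\xi$, closing a cut edge $e$ multiplies the probability of a configuration by $2/(e^{2J_e}-1)$.

\textup{(b)} On $\Z^3$, condition on $\omega$ and on $\xi$ off a vertex $z$. If $\xi\le\la$ at the neighbors of $z$, then $\xi_z\le\la^{-2}$ has probability at most $C/\la$.

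\textup{(c)} In finite volume, given $\xi$ on a set $V$ and the edges inside $V$, the remaining edges are positively associated.
\end{lemma}
\begin{proof}
Part (a) is read off from \eqref{ES}. For (b), the logarithmic derivative of the conditional density is at least $-12\la$ on $[0,1]$. Now compare the masses of $[0,\la^{-2}]$ and $[0,\la^{-1}]$.

For (c), contract the known open edges. The density of the remaining values of $\xi$ is a product of one-site factors and an Ising partition function with couplings $J_e$. By the Griffiths inequalities its logarithm has nonnegative mixed second derivatives, so these values are associated. Given them, the edges form a random cluster model with $q=2$, which is associated and stochastically increasing in $\xi$.
\end{proof}

\subsection{Decoupling and regular scales}
Let $\varrho(V,V')$ be the maximal correlation between $\phi|_V$ and $\phi|_{V'}$. Its square is the spectral radius of the composition of the two hitting kernels. So
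\[
\varrho(V,V')^2\le\max_{v\in V}P_v(\text{the walk hits $V'$ and afterwards $V$}).
\]
Chen, Dafnis and Paouris \cite[Theorem 1]{CDP} proved that $\E\prod f_i(Z_i)\le\prod\|f_i(Z_i)\|_p$ for jointly Gaussian vectors $Z_i$ whose covariance matrix is at most $p$ times its block diagonal part. Consequently, if $A_i$ depends on the field on the vertices and cables inside $V_i$, and the finite sets $V_i$ are disjoint, then
\begin{equation}\label{dec}
\P\Big(\bigcap_iA_i\Big)\le\prod_i\P(A_i)^{1/p},\qquad p=1+\max_i\sum_{j\ne i}\varrho(V_i,V_j).
\end{equation}

We use two theorems of Drewitz, Pr\'evost and Rodriguez. They apply to all networks, with uniform constants.
\begin{itemize}
\item \cite[Theorem 1.1]{DPR25}: $\P(x\ar\partial B(x,s))\lesssim s^{-1/2}$.
\item \cite[Theorem 1.1]{DPR26}: let $t\in(0,1]$, $s<ct^C$ and $R\ge C/s$. Consider the positive open edges inside a graph ball of radius $R$. With probability at least $1-Cs^c$, each of their components of diameter at least $tR$ has at least $(sR)^{5/2}$ vertices and capacity at least $sR$.
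\end{itemize}

Call the scale $s$ \emph{$\e$-regular at $y$} if every open path crossing $B(y,2s)\setminus B(y,s)$ is joined, within this annulus, to a connected set with at least $\e s^{5/2}$ vertices and capacity at least $\e s$.

\begin{lemma}\label{l:reg}
There is a large constant $L_0$ such that the following hold on every network.

\textup{(a)} For every $k$ there is $\e>0$ such that, if $s_1$ and $s_2/s_1$ are large, then with probability at least $1-(s_1/s_2)^k$ at least half of the scales $L_0^j\in[s_1,s_2]$ are $\e$-regular at $y$.

\textup{(b)} For large $s$, $\P(B(y,s)\ar\partial B(y,L_0s))\le1/100$, and $\P(B(y,s)\ar\partial B(y,2s))\le1-c$.
\end{lemma}
\begin{proof}
Cover the middle sphere of the annulus by boundedly many graph balls of radius $cs$ whose doubles lie in the annulus. Apply the second theorem above to the doubles, for both signs. This shows that a large scale fails to be $\e$-regular with probability at most $C\e^c$.

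The annuli at scales $L_0^i$ and $L_0^j$ have $\varrho\lesssim L_0^{-|i-j|/2}$, so \eqref{dec} holds with $p\le2$. Hence half of $J$ given scales fail with probability at most $2^J(C\e^c)^{J/4}$. This gives (a).

Suppose that $s$ and $L_0s/2$ are $\e$-regular and that the crossing in (b) occurs. Then there are $c\e^2s^5L_0^{5/2}$ connected pairs of vertices in the two annuli. By \eqref{twopt} the mean number of such pairs is $O(s^5L_0^2)$. The crossing therefore has probability at most $C\e^c+C\e^{-2}L_0^{-1/2}$, which is small if $\e$ is small and then $L_0$ is large. The last claim follows by a covering argument and FKG.
\end{proof}

\section{Change of mesh}\label{s:mesh}
Let $M\ge10$ be an integer, let $b$ be a power of two, and put $N=Mb$. Let $0\le s\le b/4$. For $z\in B_{3M}$ let $Q_z^s=B(bz,b/2+s)$.

Define $\Gamma(b,s)$ as the family of sets $S\subset B_{3M}$ with the following property: there is an open path from $B_{N+s}$ to $B_{2N-s}^c$, each edge of which lies in some $Q_z^s$ with $z\in S$. This family increases with $s$. A set $\cU$ of families is \emph{increasing} if it is closed under enlarging the family. The main result of this section concerns $\Z^3$.

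\begin{proposition}\label{p:mesh}
There is $\eta>0$ such that for all large powers of two $b\le b'$, all $M\le b^\eta$ and all increasing $\cU$,
\begin{align*}
\P(\Gamma(b,0)\in\cU)&\le\P(\Gamma(b',b'/4)\in\cU)+b^{-\eta},\\
\P(\Gamma(b',0)\in\cU)&\le\P(\Gamma(b,b/4)\in\cU)+b^{-\eta}.
\end{align*}
\end{proposition}

The proof rests on two lemmas. For $y\in\ell\Z^3$, let $\sT(y)$ be the event that at least three distinct components of $\omega$ restricted to $B(y,r)\setminus B(y,10\ell-1)$ join the two boundaries of this annulus.

\begin{lemma}\label{l:rep}
There is $c_1\in(0,1)$ with the following property. Suppose that the networks $c,c'$ differ only in the cube with corner $y$, and let $r\ge20\ell$.

\textup{(a)} The laws of $\phi$ on the vertices and cables outside $B(y,10\ell-1)$ are within $C\ell^{-c_1}$ in total variation.

\textup{(b)} Consider the open edges not inside $B(y,r)$, together with the partition of $\partial B(y,r)$ induced by the open edges inside. The two laws of this pair are within $C\ell^{-c_1}+\P_c(\sT(y))$.
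\end{lemma}

\begin{lemma}\label{l:three}
There is $c_2\in(0,1)$ with the following property. Fix $\theta>0$, let $N$ be large, and suppose that $\ell\ge\sqrt N$ and $N^\theta\ell\le r\le N$. Then on every network
\[
\sum_{y\in\ell\Z^3\cap B_{5N}}\P(\sT(y))\le(N/r)^3(\ell/r)^{c_2}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{p:mesh}]
We compare $\Z^3$ with $2\Z^3$ at the same $b$. Put
\[
\theta=c_1/20,\quad\theta'=c_2\theta/10,\quad\ell=N^{1-\theta},\quad r=N^{1-\theta'},\quad N'=N^{1+\theta}.
\]

\step{Step 1. Cubes near the annulus.} Call $y$ \emph{$s$-clear} if each of its coordinates is at distance more than $r+1$ from $\frac b2\Z\pm s$. Then $B(y,r+1)$ is contained in, or disjoint from, each $Q^s_z$ and each of $B_{N+s}$, $B_{2N-s}$. So $\Gamma(b,s)$ is a function of the pair in Lemma \ref{l:rep}(b).

Put $s_k=s+3kr$ for $k=0,\dots,3$, and assume $s_3\le b/4$. A given coordinate of $y$ spoils at most one $s_k$, so every $y$ is $s_k$-clear for some $k$. We make the cubes with $y\in B_{5N}$ coarse in four rounds. Round $k$ treats the $s_k$-clear cubes not yet treated, and tracks the event $\{\Gamma(b,s_k)\in\cU\}$. Passing to the next round only enlarges this event.

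Within a round we always choose the remaining cube that minimizes $\P(\sT(y))$ in the current network. When $j$ cubes remain, this minimum is at most $1/j$ times the bound of Lemma \ref{l:three}. The total error is therefore at most
\[
C(N/\ell)^3\ell^{-c_1}+C(N/r)^3(\ell/r)^{c_2}\log N\le N^{-c}.
\]

\step{Step 2. Distant cubes.} By Lemma \ref{l:rep}(a), the other cubes meeting $B_{N'+1}$ can be changed at a total cost $C(N'/\ell)^3\ell^{-c_1}\le N^{-c}$.

Next, two networks that agree on $B_{N'}$ give laws on $B_{4N}$ within $C(N/N')^{1/2}$. Indeed, in both cases $\phi$ is the same zero boundary field in $B_{N'}$ plus an independent harmonic function $h$, with $\E h^2\lesssim1/N'$ on $B_{8N}$. The product of $h$ with a cutoff at scale $N$ has expected energy $O(N/N')$, and the Cameron--Martin formula applies.

\step{Step 3. Conclusion.} Ignoring the subdivision of the edges costs at most $2$ in $s$. The clusters of $2\Z^3$ are dilations of those of $\Z^3$. So for some $\eta'>0$, all $M\le b^{\eta'}$ and all $\sigma\le1/5$,
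\[
\P\big(\Gamma(b,\sigma b)\in\cU\big)\le\P\big(\Gamma(b/2,(\sigma+b^{-\eta'})b/2)\in\cU\big)+b^{-\eta'} .
\]
Making the cubes fine instead of coarse gives the same inequality with $b$ and $b/2$ interchanged. We sum over the dyadic scales between $b$ and $b'$, and take $\eta<\eta'$.
\end{proof}

\subsection{Replacing one cube}
Put $\fB=\cE_c-\cE_{c'}$, a sum over the edges where $c\ne c'$. Lemma \ref{l:hom} in the appendix states that if $h,h'\ge0$ are harmonic in $B(y,9\ell)$ for $c$ and $c'$ respectively, then
\begin{equation}\label{hom}
|\fB(h,h')|\lesssim\ell^{1-c_1}h(y)h'(y).
\end{equation}
The functions may be extended arbitrarily to vertices missing from their own network. By harmonicity this does not affect $\fB(h,h')$.

Suppose that $h_1,h_2$ and $h_1',h_2'$ are the harmonic extensions of the same two boundary functions, for $c$ and $c'$, in a domain containing $B(y,9\ell)$. Harmonic functions are orthogonal to functions vanishing on the boundary, so
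\begin{equation}\label{orth}
\cE_c(h_1,h_2)-\cE_{c'}(h_1',h_2')=\fB(h_1,h_2').
\end{equation}

\begin{proof}[Proof of Lemma \ref{l:rep}]
(a) It suffices to compare the laws on $\Sigma=\partial B(y,10\ell)$. For $u\in\Sigma$ let $H_u,H_u'$ be the harmonic extensions of $\1_u$ into the box. By \eqref{orth}, the two precision matrices differ by the matrix $\mathbf b(u,v)=\fB(H_u,H'_v)$.

The total variation distance is at most $C\operatorname{tr}(G\mathbf bG\mathbf b)^{1/2}$ \cite{DMR}. By \eqref{hom} this is at most
\[
C\ell^{1-c_1}\sum_{v,w\in\Sigma}H'_v(y)G(v,w)H_w(y)=C\ell^{1-c_1}\sum_{v\in\Sigma}H'_v(y)G(v,y)\lesssim\ell^{-c_1}.
\]

(b) Couple the two fields as in (a). Reveal the field outside $B(y,r)$. Then reveal the cable clusters of $\partial B(y,r)$ in the annulus, stopping at $\Sigma$. By the strong Markov property \cite{Lupu}, what remains is a GFF whose boundary values vanish except at the points of $\Sigma$ that were reached.

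Off $\sT(y)$, at most two of the revealed clusters reach $\Sigma$. The partition is already determined unless there are exactly two, with the same sign. In that case let $h_1,h_2$ be the harmonic extensions of $\xi$ from their respective points on $\Sigma$.

The probability that the two clusters are not joined is $e^{2\cE_c(h_1,h_2)}$ \cite{LW}. Indeed, flipping the sign of the second cluster shows that this probability is the ratio of the Gaussian weights of the boundary conditions $h_1-h_2$ and $h_1+h_2$. By \eqref{hom} and \eqref{orth}, the probabilities for $c$ and $c'$ differ by at most $C\ell^{1-c_1}h_1(y)h_2'(y)$.

Now $h_1(y)+h_2(y)$ is the absolute value of the conditional mean of $\phi_y$. Its second moment is at most that of the conditional mean given $\phi|_\Sigma$, which is $O(1/\ell)$. The same holds for $c'$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

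\subsection{Three arms}
\begin{proof}[Proof of Lemma \ref{l:three}]
Let $\kappa=(r/\ell)^\delta$, where $\delta\le1/16$ is chosen at the end. The \emph{middle annulus} around $y$ has radii $\kappa^2\ell$ and $r/\kappa^2$.

\step{Step 1. From arms to clusters.} Let $\sT^*(y)$ be the event that three distinct clusters of $\omega$, all contained in $B(y,r)$, cross the middle annulus. We claim that
\begin{equation}\label{tstar}
\P(\sT(y))\le2\P(\sT^*(y))+\negl .
\end{equation}
We work in a large box with zero boundary values, and let it grow at the end.

Let $\mathcal M$ be generated by $\xi$ and $\omega$ in the middle annulus. Let $\sT'\supset\sT(y)$ be the event that three crossing components of the middle annulus are not joined within $B(y,r)\setminus B(y,10\ell-1)$. Let $\mathsf X$ be the event that one of the annuli with radii $(20\ell,\kappa\ell)$ and $(r/\kappa,r/2)$ is crossed. Then $\sT'\cap\mathsf X^c\subset\sT^*(y)$.

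Given $\mathcal M$, both $\sT'$ and $\mathsf X^c$ are decreasing. So Lemma \ref{l:ES}(c) gives
\[
\P(\sT^*(y))\ge\tfrac12\big(\P(\sT')-\P(\mathsf Y)\big),\qquad\mathsf Y=\{\P(\mathsf X\mid\mathcal M)>\tfrac12\}.
\]
The maximal correlation between the middle annulus and the other two is $\varrho\lesssim\kappa^{-1/2}$. By \eqref{dec} and Lemma \ref{l:reg}(b),
\[
\tfrac12\P(\mathsf Y)\le\P(\mathsf X\cap\mathsf Y)\le(\P(\mathsf Y)/50)^{1/(1+\varrho)}.
\]
Hence $\P(\mathsf Y)\le2^{-1/\varrho}$, and \eqref{tstar} follows.

\step{Step 2. Counting triples.} Let $I=B(y,\kappa^4\ell)$ and $I'=B(y,r)\setminus B(y,r/\kappa^3)$. Set
\[
g_y(O)=\frac1{\ell^3r^2}\sum_{u\in I,\,v\in I'}G_O(u,v).
\]
Let $\mathcal K(y)$ be the set of clusters $\cC\subset B(y,r)$ that cross the middle annulus and satisfy
\[
|\cC\cap I|\ge\ell^{5/2}/\kappa,\qquad|\cC\cap I'|\ge r^{5/2}/\kappa^8,\qquad g_y(\cC)\le\kappa^{16}(\ell/r)^{c_0}.
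\]

For a suitable $c_0>0$ not depending on $\delta$, these three conditions hold for all such crossing clusters outside an event of probability $(\ell/r)^{10}$. For the first two, apply Lemma \ref{l:reg}(a) to $[\kappa^2\ell,\kappa^3\ell]$ and to $[r/\kappa^3,r/2\kappa^2]$, with $\e$ depending on $\delta$. For the third, apply it to $[\kappa^4\ell,r/\kappa^4]$, with $\e$ not depending on $\delta$. At each regular scale $s$, a walk from $I$ hits $\cC$ between distances $2s$ and $L_0s$ with probability at least $c\e$. So it leaves $B(y,r/2\kappa^3)$ without hitting $\cC$ with probability at most $(\ell/r)^{c_0}$.

Given some clusters with vertex set $O$, count the connected pairs in $I\times I'$ using \eqref{twopt}. The expected number of further clusters in $\mathcal K(y)$ is then at most $\kappa^C(\ell/r)^{1/2}g_y(O)$. We use this for the third cluster of a triple and then for the second, noting that $g_y$ is decreasing. We obtain
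\begin{align*}
\P(|\mathcal K(y)|\ge3)&\le\kappa^C\frac\ell r\,\E\sum_{\cC\in\mathcal K(y)}g_y(\cC)^2\\
&\le\kappa^C\Big(\frac\ell r\Big)^{1+c_0}\E\sum_{\cC\in\mathcal K(y)}g_y(\cC).
\end{align*}

\step{Step 3. Summing over $y$.} Fix $\cC$. By the hitting estimate of Section \ref{s:net}, a walk from any vertex $v$ spends expected time $O(\kappa^8\ell^2\log N)$ in $B(\cC,2\kappa^4\ell)$ before it hits $\cC$. There are $O(r^3)$ relevant $v$, and each $u$ lies in $I$ for $O(\kappa^{12})$ values of $y$. Therefore
\[
\sum_{y:\,\cC\in\mathcal K(y)}g_y(\cC)\le\kappa^Cr/\ell .
\]
Counting connected pairs at distance at most $2r$ shows that the expected number of clusters in $\bigcup_y\mathcal K(y)$ is at most $\kappa^CN^3r^2/r^5$. The sum in the lemma is thus at most $\kappa^C(N/r)^3(\ell/r)^{c_0}$, with $C$ independent of $\delta$. Choose $\delta$ small.
\end{proof}

\section{Upper bounds on the intrinsic metrics}\label{s:up}
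From now on we work on $\Z^3$. Besides $\sR$ and $\sD$ we need a third pseudometric, a weighted count of cut edges. Give the edge $e$ the weight
\[
\mathsf w(e)=\min\{1,\,2/(e^{2J_e}-1)\},
\]
where $J_e$ is computed from the occupation field of the loops and paths under consideration. Let $\sP(u,v)$ be the total weight of the cut edges separating $u$ from $v$.

Each $\rho\in\{\sR,\sD,\sP\}$ satisfies the triangle inequality and is at most $1$ across an open edge. It decreases when loops, paths or edges are added, and it is infinite between different clusters. A subscript indicates the graph in which it is computed.

Let $X$ be independent of $\cL$. For $i<j$ put $t=j-i$. Let $H[i,j]$ be the graph covered by $X[i,j]$ and by the loops contained in its $\sqrt t\log(e+t)$-neighborhood. Put
\[
W[i,j]=\rho_{H[i,j]}(X_i,X_j).
\]
Since $H[i,j]$ increases with the interval, $W$ is subadditive. For real $n\ge1$ define
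\begin{equation}\label{defa}
a(n)=a_\rho(n)=\min\big\{a\ge1:\ \P(W[0,t]>a)\le t/n^2\text{ for all }t\ge1\big\}.
\end{equation}
This is nondecreasing in $n$ and at most $n^2$. Let $V(x,n)$ be the set of vertices of $B(x,n)$ whose cluster is not contained in $B(x,2n)$.

\begin{proposition}\label{p:up}
There is a constant $A$ such that for each $\rho$ the following hold w.o.p.

\textup{(a)} $W[i,j]\le\la^Aa(n)$ for all $0\le i<j\le n^2$.

\textup{(b)} $V(x,n)$ can be partitioned into at most $\la^A$ sets, called \emph{pieces}. Each piece is a union of components of $\omega\cap B(x,n)$, and has $\rho$-diameter at most $\la^Aa(n)$ in $\omega\cap B(x,4n)$.
\end{proposition}

\begin{proof}
\step{Step 1. Along the path.} Consider the dyadic intervals in $[0,\la^3n^2]$, and call one \emph{bad} if $W>a(n)$ on it. Intervals of length one are never bad.

Fix a length $t$. By transience and Gaussian bounds, w.o.p.\ the neighborhood of each interval of length $t$ meets at most $\la^C$ of the others. Given $X$, intervals with disjoint neighborhoods use independent loops. Moreover, the conditional probabilities of being bad are independent across disjoint intervals, with mean at most $t/n^2$. So the probability that $k$ intervals are bad and have disjoint neighborhoods is at most $\la^{3k}/k!$. With $k=\la^4$ we see that w.o.p.\ there are at most $\la^C$ bad intervals in all.

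Split any interval into $O(\la)$ dyadic ones, and keep halving those that are bad. This produces at most $\la^C$ intervals, none of them bad, and (a) follows.

\step{Step 2. In a box.} Let $\mathcal D$ be the interior of $B(x,4n)$. Start $X$ at any vertex of $\mathcal D$, and stop it on exit. This takes at most $\la^3n^2$ steps w.o.p.

Declare an interval of length $t\ge2$ bad also when its neighborhood leaves $\mathcal D$. Whenever $X$ is within distance $C\la\sqrt t$ of $\partial\mathcal D$, it exits within $C\la^2t$ steps with probability at least $c$. So w.o.p.\ there are at most $\la^C$ new bad intervals. As before, w.o.p.\ all $i<j$ before the exit satisfy
\begin{equation}\label{inbox}
\rho_{\omega(X[i,j]\cup\cL_{\mathcal D})}(X_i,X_j)\le\la^Ca(n).
\end{equation}
Insert this in \eqref{dynkin}, and use $\P(\xi_u\le n^{-k})\lesssim n^{-k}$ for arbitrary $k$. It follows that w.o.p.\ every cluster of $\omega(\cL_{\mathcal D})$ has $\rho$-diameter at most $\la^Ca(n)$.

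\step{Step 3. The other loops.} A \emph{strand} is a portion of a loop that runs from its first visit to $B(x,2n)$ after a visit to $\partial\mathcal D$, until its next visit to $\partial\mathcal D$. The loop measure of the loops with $k$ strands is at most $Ce^{-ck}$. So w.o.p.\ there are at most $\la^2$ strands.

The intensity of the strands starting at $u$ is at most $C$ times the law of $X$ started at $u$ and stopped on $\partial\mathcal D$. The strands are independent of $\cL_{\mathcal D}$. Hence w.o.p.\ all of them satisfy \eqref{inbox}.

Also, w.o.p.\ at most $\la^2$ clusters of $\omega(\cL_{\mathcal D})$ join $B(x,n)$ to $\partial B(x,2n)$. Indeed, reveal these clusters one at a time. By Lemma \ref{l:reg}(b), the conditional probability that there is a further one is always at most $1-c$.

Now take $v\in V(x,n)$ and an open path from $v$ to $\partial B(x,2n)$. Either this path lies in one of the clusters just counted, or its first edge outside $\omega(\cL_{\mathcal D})$ has an endpoint on a strand. In the second case $v$ is within $\rho$-distance $\la^Ca(n)+1$ of that strand. So $V(x,n)$ is covered by $2\la^2$ sets of diameter at most $\la^Ca(n)$. Merging those that meet or are joined by an open edge gives the pieces.
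\end{proof}

We record two consequences. By (a) and subadditivity,
\begin{equation}\label{doub}
a(N)\le\la^C(N/m)^2a(m),\qquad m\le N\le m^2 .
\end{equation}
Next, cover $B(x,3n)$ by overlapping boxes of radius $n/10$, and add up the diameters of their pieces. This shows that w.o.p.
\begin{equation}\label{chain}
\begin{gathered}
\text{the ends of every open path in $B(x,3n)$ of diameter at least $n/2$}\\
\text{are at $\rho$-distance at most $\la^Ca(n)$.}
\end{gathered}
\end{equation}

\section{Lower bounds on the intrinsic metrics}\label{s:low}
The resistance between two sets is computed with each set wired. The goal of this section is the following counterpart of Proposition \ref{p:up}.

\begin{proposition}\label{p:low}
For $\rho\in\{\sR,\sD\}$ we have $a(n)\ge\la^{-C}n^{1/2}$, and w.o.p.
\[
\rho\big(B(x,n),B(x,3n/2)^c\big)\ge\la^{-C}a(n).
\]
\end{proposition}

We first prove this at scales where $a$ grows. Let $A_0=A+20$. For a large scale $m$, with $\la=\log m$, put $m_1=m/\la^{4A_0}$ and $r=m\la^3$. Call $m$ \emph{good} for $\rho$ if
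\[
a(m)\ge\la^{A_0}a(m_1).
\]
At a good scale, the bounds of Proposition \ref{p:up} at scale $m_1$ are at most $\delta:=\la^{-20}a(m)$.

\subsection{A resistant dangling end}
\begin{lemma}\label{l:gad}
Let $m$ be good for $\rho\in\{\sR,\sD,\sP\}$. Let $r\le|y-u_0|\le2r$ and $Q=B(y,|y-u_0|-3)$. Start $X$ at $y$. There are a stopping time $T$ and an event of probability at least $\la^{-C}$, determined by $X[0,T]$ and $\cL$, on which $X[0,T]\subset Q$, $X_T\in B(u_0,r/1000)$, and the following holds.

Let $\gamma$ be any extension of $X[0,T]$ by a cable path in $B(u_0,r/500)$ that ends at a vertex $v$. Let $\cL'\subset\cL$ contain all the loops inside $Q$. Then in $\omega(\gamma\cup\cL')$, possibly with one more edge at $v$, every $z$ with $\rho(v,z)\le\la^{-6}a(m)$ lies in $B(u_0,r/20)$.
\end{lemma}

\begin{proof}
Write $a=a(m)$. By symmetry assume that $\mathbf v=(u_0-y)/|u_0-y|$ has first coordinate $1$.

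\step{Step 1. A resistant segment with exposed ends.} By \eqref{defa} there is $t<m^2$ with $\P(W[0,t]>a/2)>t/m^2$. Proposition \ref{p:up}(a) at scale $m_1$ forces $t>m_1^2$. So this probability is at least $\la^{-8A_0}$.

Call an interval a \emph{bridge} if on it the first coordinate $X^1$ stays between its values at the two ends. We decompose $[0,t]$ into bridges as in \cite{HW}. Cut at a maximum of $X^1$, then at the last minimum of what follows, then at the last maximum of what follows, and so on. Do the same backwards in time.

The ranges of successive bridges are nested. If $k$ of them have heights in $[h,2h)$, then $X^1$ makes $k$ traversals of size $h$ while staying in an interval of length $2h$. From a given starting time this has probability at most $Ce^{-ck}$. So w.o.p.\ there are at most $\la^4$ bridges, and when $W[0,t]>a/2$ one of them has $W\ge a/(2\la^4)$.

Put $s=m/\la^{21A_0}$ and $\sigma=\la s$. Round the ends of that bridge inwards to multiples of $s^2$. W.o.p.\ this lowers $W$ by at most $2\delta$ and moves each end by at most $\sigma$.

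We also exclude late returns to the ends. By reflection and the local limit theorem, a walk from $0$ has $X^1\ge-C\sigma$ up to time $j$ and $X_j\in B_{C\sigma}$ with probability $O(\sigma^5j^{-5/2})$. After a visit to $B_{100\sigma}$, the walk stays in $B_{200\sigma}$ for $\sigma^2$ steps with probability at least $c$. So a visit to $B_{100\sigma}$ after time $m_1^2$, with $X^1\ge-\sigma$ until then, has probability $O((\sigma/m_1)^3)$. Summing over the $(m/s)^2$ starting times, and over both directions of space and of time, gives $O(\la^{3-9A_0})$. This is much smaller than $\la^{-8A_0}$.

By the pigeonhole principle and reflection, there is a deterministic $\tau\in(m_1^2,m^2]$ such that with probability at least $\la^{-C}$:
\begin{enumerate}
\item[(i)] $W[0,\tau]\ge\la^{-5}a$;
\item[(ii)] $X^1_0-\sigma\le X^1_j\le X^1_\tau+\sigma$ for all $j\le\tau$;
\item[(iii)] up to time $\tau$, the box $B(X_0,100\sigma)$ is visited only in the first $m_1^2$ steps, and $B(X_\tau,100\sigma)$ only in the last $m_1^2$ steps;
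\item[(iv)] $X[0,\tau]\subset B(X_0,r_1/10)$, where $r_1=\sqrt\tau\log(e+\tau)$.
\end{enumerate}

\step{Step 2. Placing the segment.} Let $y_1=u_0-(r/100)\mathbf v$. The \emph{horn} from $p$ in direction $\pm\mathbf v$ is the union of the boxes $B(p\pm t\mathbf v,2\sigma+t/1000)$ over $t\ge0$. We ask the path from $y$ to do three things in turn.
\begin{itemize}
\item It follows the horn from $y_1$ in direction $-\mathbf v$ inwards, inside $Q$, until it hits $B(y_1,\sigma)$ at a point $p_-$. Call this part $\gamma_-$.
\item It performs a segment $\gamma_0$ as in Step 1, ending at a point $p_+$.
\item It follows the horn from $p_+$ in direction $\mathbf v$ until it is within $r/10^4$ of $u_0-(r/2000)\mathbf v$. This defines $T$.
\end{itemize}
Each horn costs a constant factor per dyadic scale, so a factor $(\sigma/r)^C\ge\la^{-C}$ in all. Let $\gamma_+$ be the last part together with the extension in the statement.

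Cover the portions of the horns used, and $B(u_0,r/500+1)$, by $O(\log\la)$ boxes with radii close to the local width. Add the box $B(p_-,r_1/4)$. We require that no cluster of $\cL$ cross from any of these boxes to the boundary of its double. Given the path, these events and (i) are all decreasing in $\cL$. By FKG and Lemma \ref{l:reg}(b), everything holds together with probability at least $\la^{-C}$.

Let $H$ be the graph $H[0,\tau]$ attached to $\gamma_0$. Let $P_-$ and $P_+$ be the sets of vertices visited in the first and in the last $m_1^2$ steps of $\gamma_0$. Discarding a negligible event, both have $\rho_H$-diameter at most $\delta$.

\step{Step 3. There are no shortcuts.} Because of the box $B(p_-,r_1/4)$, the cluster of $\gamma_0$ in $\omega(\gamma_0\cup\cL')$ is the same as in $H$, with the same occupation field.

Let $V_\pm$ consist of the vertices within distance $1$ of $\gamma_\pm$, together with their clusters in $\omega(\cL')$. By construction
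\[
V_\pm\subset B(p_\pm,20\sigma)\cup\{x:\pm(x^1-p^1_\pm)>2\sigma\},\qquad V_+\subset B(u_0,r/50).
\]
By (ii) and (iii), a vertex of $\gamma_0$ within distance $1$ of $V_\pm$ belongs to $P_\pm$. The sets $V_+$ and $V_-$ could meet only within $40\sigma$ of both $p_+$ and $p_-$, which (iii) excludes.

An edge of the final graph that is not in $\omega(\gamma_0\cup\cL')$ lies inside $V_+$ or inside $V_-$. An edge of $\omega(\gamma_0\cup\cL')$ leaving $V_\pm$ is not in $\omega(\cL')$, so it has an endpoint on $\gamma_0$, and hence in $P_\pm$. Therefore every edge leaving $V_\pm\cup P_\pm$ is an edge of $H$ that starts in $P_\pm$.

It follows that $\rho(v,z)\ge\frac14\la^{-5}a$ for every $z\in V_-$. For $\sD$, we lose at most $2\delta$. For $\sP$, the cut edges of $H$ that separate $P_-$ from $P_+$ and touch neither remain cut edges with the same weights, so we lose at most $2\delta+2$. For $\sR$, the unit voltage between $p_-$ and $p_+$ in $H$ oscillates by at most $(\delta\la^5/a)^{1/2}\le1/4$ on $P_\pm$. Truncating it, and extending it by constants to $V_\pm$, multiplies its energy by at most $4$.

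All other vertices of the cluster of $v$ lie in $V_+$ or in $B(p_-,r_1)$, and hence in $B(u_0,r/20)$.
\end{proof}

\subsection{Cut edges}
The order $n^{1/2}$ for the number of cut edges was found in \cite{CDcut}. We need it in the following form.

\begin{lemma}\label{l:cut}
For large $n$, $a_\sP(n)\le\la^Cn^{1/2}$.
\end{lemma}
\begin{proof}
Let $|y-v|\asymp r$, and let $\cC(y)$ be the cluster of $y$. Close a cut edge using Lemma \ref{l:ES}(a), condition on $\cC(y)$, and apply \eqref{twopt}. This gives
\[
\E[\xi_v\sP(y,v)\1_{y\ar v}]\lesssim\E\sum_{u\in\cC(y),\,w\sim u}G_{\cC(y)}(v,w)\le\E\big[P_v(\text{hit }\cC(y))\big]\lesssim r^{-1/2}.
\]
The last step uses the one-arm bound, since a set of diameter $s\le cr$ containing $y$ is hit with probability $O(s/r)$.

Let $m$ be good for $\sP$. Apply Lemma \ref{l:gad} with $\cL'=\cL$, and sum \eqref{dynkin} over $v\in B(u_0,r/500)$. The walk remains in that box for order $r^2$ further steps. Since $\xi_y\le\la$ w.o.p.,
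\begin{align*}
\la^{-C}r^2&\le\sum_v\E\big[\xi_y\xi_v;\,y\ar v,\ \sP(y,v)>\la^{-6}a_\sP(m)\big]\\
&\lesssim\la^7r^{5/2}/a_\sP(m)+\negl .
\end{align*}
This proves the claim at good scales. At any other scale, $a_\sP(m)<(m/m_1)^{1/4}a_\sP(m_1)$, and the claim follows by induction.
\end{proof}

\subsection{Intrinsic balls are small}
Let $m$ be good for $\rho\in\{\sR,\sD\}$, and put $a_1=\frac12\la^{-6}a(m)$. Fix a vertex $x$, with cluster $\cC$. In a subgraph $\cH\ni x$ of $\cC$, call $v$ \emph{close} if
\[
\rho_\cH(x,v)\le a_1\quad\text{and}\quad\sD_\cH(x,v)\le m^4.
\]
Start from $\{x\}$, and repeatedly add all open paths of diameter at most $10m_1$ that begin at a close vertex. Close vertices remain close, so this stabilizes at a finite graph $\cH$.

Let $K$ be the set of close vertices of $\cH$, and let $U=B(K,r/4)$. The set $U$ is connected. It can be found by revealing $\phi$ one vertex at a time, together with the edges between revealed vertices, without ever looking outside $U$.

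\begin{lemma}\label{l:ball}
W.o.p., $K\subset B(x,\la^Cm)$.
\end{lemma}
\begin{proof}
Put $L=r\la^4$ and $F=\1\{\capa U\ge\Theta\}$. Here $\Theta\ge CL$ will be chosen at the end, and no other constant depends on it. When $F=1$, the cluster $\cC$ has diameter at least $L$.

Let $\nu_O(y)$ be the probability that the walk from $y$ never hits $O$, and put $\nu=\nu_{B(K,r/2)}$. Call $y$ \emph{admissible} if $r\le\dist(y,\cC)\le2r$ and $\dist(y,K)\le L$. We bound
\[
Z=\E\Big[F\sum_{y\text{ admissible}}\nu(y)\Big]
\]
from below and from above.

\step{Step 1. Admissible points are exposed.} Place $\la^2$ points on a line with spacing $\la r$. By Lemma \ref{l:reg}(b) and \eqref{dec} with $p\le2$, w.o.p.\ around one of them the annulus with radii $2r$ and $2L_0r$ is not crossed. So w.o.p., when $F=1$, every box of radius $L/8$ centered in $B(x,m^5)$ contains a point at distance more than $2r$ from $\cC$.

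Let $Y$ be the set of points at distance between $L/5$ and $L/2$ from $K$. Pair $\nu$ with a cutoff whose gradient is $O(1/L)$ and is supported in $Y$. Since $|\nabla\nu|\lesssim\nu/L$ on $Y$, this gives
\[
\capa U\le\capa B(K,r/2)\lesssim L^{-2}\sum_{y_0\in Y}\nu(y_0).
\]

Fix $y_0\in Y$. Choose $y_1\in B(y_0,L/8)$ with $\dist(y_1,\cC)>2r$. Move from $y_1$ in a straight line towards a point $k\in K$ nearest to $y_0$, and stop at the first point $y_2$ at distance $3r/2$ from $\cC$. All points of $B(y_2,r/4)$ are admissible.

The open box centered at $y_0$ with $k$ on its boundary is convex and misses $K$. So along the segment, the distance to $B(K,r/2)$ is at least $c\max\{r,|\cdot-k|\}$. A Harnack chain of length $O(\log(L/r))$ gives $\nu\ge\la^{-C}\nu(y_0)$ on $B(y_2,r/4)$. Each point is produced by $O(L^3)$ choices of $y_0$, so
\begin{equation}\label{Zlow}
Z\ge\la^{-C}r^2\,\E[F\capa U]-\negl .
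\end{equation}

\step{Step 2. A dangling end is available.} For each vertex $v$ at lattice distance two from $\cC$, fix a path $v\sim w\sim u$ with $u\in\cC$. Let $\cC'$ be the cluster of $v$, after opening $vw$ if $v$ and $w$ are not yet connected.

Let $\mathcal A(y,v)$ be the event that $y$ is admissible, that $v\in B(y,3r)$ is such a vertex, that $y\ar v$, and that all $z\in\cC'$ with $\rho_{\cC'}(w,z)\le a_1$ lie in $B(u,r/8)$. This event depends only on $\omega$.

Condition on the cable cluster of $x$, and suppose that $F=1$ and $y$ is admissible. Apply Lemma \ref{l:gad} with $u_0$ a point of $\cC$ nearest to $y$, and with $\cL'$ the loops avoiding the cable cluster. After time $T$, the walk reaches lattice distance two from $\cC$ before leaving $B(u_0,r/500-1)$, with probability at least $c/\la$. Stop it there, and use \eqref{dynkin} in the complement of the cable cluster. Since $\xi_y,\xi_v\le\la$ w.o.p., we get
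\[
\sum_v\P(\mathcal A(y,v)\mid\text{cable cluster of }x)\ge\la^{-C}.
\]
Let $\mathcal A'(y,v)$ require in addition that $\xi\ge\la^{-2}$ at $y,u,v,w$. By Lemma \ref{l:ES}(b),
\begin{equation}\label{Zmid}
Z\le\la^C\sum_{y,v}\E\big[F\nu(y)\1_{\mathcal A'(y,v)}\big]+\negl .
\end{equation}

\step{Step 3. Attaching it.} On $\mathcal A'(y,v)$, attach $\cC'$ to $\cC$ by opening $uw$. Let $K',U',F'$ be the objects defined from the new configuration.

Since $uw$ is a cut edge, distances between vertices of $\cC$ are unaffected at every stage of the construction of $\cH$. A vertex of $\cC'$ can be close only if $u$ is close. In that case, a short path from it can enter $\cC$ only along short paths from $u$. Hence $K'\cap\cC=K$ and $K'\subset B(K,r/8)$. In particular
\[
F'\ge F,\qquad\nu_{U'}(y)\ge\nu(y),\qquad\dist(y,K')\le L,
\]
and $y$ now belongs to the cluster of $x$.

By Lemma \ref{l:ES}(a), given $\xi$, the old configuration is at most $\la^8\mathsf w(uw)$ times as likely as the new one. Given $y$ and the new configuration, the old one is determined by the edge $uw$ and at most $12$ further choices. That edge is a cut edge in $B(y,4r)$ separating $x$ from $y$.

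Such cut edges are linearly ordered. So those lying in a given piece of $B(y,4r)$ all separate the same two points of that piece. By Proposition \ref{p:up}(b) for $\sP$ and Lemma \ref{l:cut}, their total weight over all pieces is w.o.p.\ at most $\la^Cm^{1/2}$. Thus \eqref{Zmid} yields
\begin{equation}\label{Zup}
Z\le\la^Cm^{1/2}\,\E[F\mathfrak M]+\negl,\qquad\mathfrak M=\sum_{y\in B(K,L)}\nu_U(y)\,\xi_y\1_{y\in\cC}.
\end{equation}

\step{Step 4. The Gaussian bound.} Let $H_U(y,w)$ be the hitting distribution of $U$, and put $\mu(w)=\sum_{y\in B(K,L)}\nu_U(y)H_U(y,w)$. By reversibility, for $w\in U$,
\[
\mu(w)=\tfrac16\sum_{w'\sim w}E_{w'}\big[\text{time spent in }B(K,L);\ U\text{ is never hit}\big],
\]
while $e_U(w)=\sum_{w'\sim w}\nu_U(w')$. From any point of $B(K,L)$, the walk hits $U$ within $L^2$ steps with probability at least $cr/L$. Hence $\mu\le\la^Cr^2e_U+\negl$.

Let $\chi$ be the sign of $\phi_x$. Given $\xi$ and $\omega$, the mean of $\chi\phi_y$ is $\xi_y\1_{y\in\cC}$. Given the field on $U$, the mean of $\phi_y$ is its harmonic extension. Using the first fact, then the second, then the first again, we get
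\[
\E[F\mathfrak M]=\E\Big[F\sum_w\mu(w)\xi_w\1_{w\in\cC}\Big]\le\la^Cr^2\,\E\big[F\chi\langle\phi,e_U\rangle\big]+\negl .
\]
As $U$ is revealed vertex by vertex, $\langle\phi,e_U\rangle$ is a martingale with conditionally Gaussian increments and predictable variation $\capa U$. The exponential martingale, with a union bound over dyadic values of its parameter, gives $|\langle\phi,e_U\rangle|\le\la\sqrt{\capa U}$ w.o.p.

Combining this with \eqref{Zlow} and \eqref{Zup}, we find a constant $C_0$ such that
\[
\E[F\capa U]\le\la^{C_0}m^{1/2}\,\E\big[F\sqrt{\capa U}\big]+\negl .
\]
Choose $\Theta=\max\{4\la^{2C_0}m,\,CL\}$. The first term on the right is then at most half of the left side, so $\E F$ is negligible. Since $U$ is connected, $\capa U<\Theta$ implies that its diameter is at most $\la^Cm$.
\end{proof}

\begin{lemma}\label{l:goodlow}
There is $C$ such that if $m$ is good for $\rho\in\{\sR,\sD\}$ and $\la^Cm\le n\le m^2$, then w.o.p.
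\[
\rho\big(B(x_0,n),B(x_0,3n/2)^c\big)\ge\la^{-C}(m/n)^3a(m).
\]
\end{lemma}
\begin{proof}
Assume that Lemma \ref{l:ball} holds for all $x\in B(x_0,n)$. The constraint $\sD_\cH\le m^4$ is then void. For $\rho=\sD$ the set $K$ is the intrinsic ball of radius $a_1$, and the claim follows.

Let $\rho=\sR$. Cover space by a grid of boxes of radius $m_1$, and consider their pieces. Let $x$ lie in a cluster of diameter more than $4m_1$, so that every vertex of this cluster lies in a piece. Let $\partial^+K$ be the set of vertices outside $K$ joined to $K$ by an open edge. By the definition of $\cH$, a piece meeting $K\cup\partial^+K$ has $\sR_\cH$-diameter at most $\delta\le a_1/16$.

At most $\la^C$ pieces $P$ meet $\partial^+K$. In each of them pick $v_P\in\partial^+K$. Let $f_P$ be the voltage in $\cH$ equal to $1$ at $x$ and $0$ at $v_P$. Its energy is at most $1/a_1$. Hence $f_P\le1/4$ on $P$, and $f_P\ge3/4$ on any piece containing $x$.

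Let $g_x$ be $\min_P(2f_P-\frac12)$ truncated to $[0,1]$ on $K$, and $0$ off $K$. The same formula gives $0$ on $\partial^+K$, so the energy of $g_x$ in $\omega$ is at most $\la^C/a(m)$. Moreover $g_x=1$ on the pieces containing $x$.

Take the maximum of the $g_x$ over one $x\in B(x_0,n)$ from each piece meeting this box. Set it equal to $1$ on the clusters of diameter at most $4m_1$ that meet $B(x_0,n)$. This is a cutoff function for the annulus, with energy at most $\la^C(n/m)^3/a(m)$.
\end{proof}

\subsection{Good scales are frequent}
\begin{lemma}\label{l:grow}
Let $\rho\in\{\sR,\sD\}$, and let $N$ be large. Suppose that $m$ is good and $m\le N\le m^2$, or that $m=1$. Then, with $\la=\log N$,
\[
a(N)\ge\la^{-C}(N/m)^{1/2}a(m).
\]
\end{lemma}
\begin{proof}
We may assume that $N/m$ exceeds a large power of $\la$. Let $\mathsf A$ be the event that $\phi_0>0$ and $0\ar\partial B_N$. Let $\pi$ be the uniform measure on $B_{3N}\setminus B_{2N}$. By the symmetry of the signs,
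\[
\E[\1_{\mathsf A}\langle\phi,\pi\rangle]=\tfrac12\sum_y\pi(y)\,\E[\xi_y\1_{0\ar y}]\gtrsim1/N .
\]
We have $\langle\phi,\pi\rangle=\cE(\phi,h)$ for $h=G\pi$, where $h\lesssim N^{-1}$ and $|\nabla h|\lesssim N^{-2}$. Take a partition of unity by tent functions $\psi_z$, $z\in m\Z^3$, supported in $B(z,m-1)$.

The Gaussian variable $\cE(\phi,h\psi_z)$ has variance $O(m/N^2)$, and is independent of the field off $B(z,m-1)$. It therefore contributes to the expectation above only on the event $\mathrm{Piv}_z$ that the edges inside $B(z,m)$ are jointly pivotal for the positive connection. The part of $h$ that vanishes on $B_{N+1}$ contributes nothing. Hence
\[
\sum_z\P(\mathsf A\cap\mathrm{Piv}_z)\gtrsim m^{-1/2}/\la .
\]
Since $\P(\mathsf A)\lesssim N^{-1/2}$, the expected number of pivotal boxes given $\mathsf A$ is at least $c(N/m)^{1/2}/\la$.

Let $n=\la^Cm$ be as in Lemma \ref{l:goodlow}, whose conclusion is trivial when $m=1$. Suppose that $k$ pivotal boxes are at distance more than $4n$ from the origin and from each other. Every open path from $0$ to $\partial B_N$ visits all of them. So w.o.p.
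\[
\rho(0,\partial B_N)\ge k\la^{-C}a(m).
\]
For $\sD$ this is immediate. For $\sR$, take the cutoff function around a pivotal box. Keep it on the vertices reachable from $0$ without entering that box, and set it to $1$ elsewhere. The $k$ resulting functions have gradients with disjoint supports, and we average them.

From any $j$ pivotal boxes we can select $k\ge j\la^{-C}-1$ as above. On the other hand, \eqref{chain} gives $\rho(0,\partial B_N)\le\la^Ca(N)$ on $\mathsf A$, w.o.p. Taking conditional expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:low}]
The first claim is Lemma \ref{l:grow} with $m=1$. If no scale in $[2m,N]$ is good, then iterating the definition gives
\[
a(N)\le\la^{A_0}(N/m)^{1/4}a(2m).
\]
Together with the first claim, this shows that there are arbitrarily large good scales.

If $m$ is good, the same inequality contradicts \eqref{doub} and Lemma \ref{l:grow} for $N=\la^{C'}m$, once $C'$ is large. So there is another good scale in $[2m,\la^{C'}m]$. Consequently, for every large $n$ there is a good $m$ with $\la^Cm\le n\le\la^{C''}m$. Lemma \ref{l:goodlow} and \eqref{doub} finish the proof.
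\end{proof}

\section{Existence of the exponents}\label{s:exp}
\begin{proposition}\label{p:exp}
There are constants $\zeta,\beta$ such that
\[
a_\sR(n)=n^\zeta e^{O((\log\log n)^2)},\qquad a_\sD(n)=n^\beta e^{O((\log\log n)^2)}.
\]
\end{proposition}

For a family $\Gamma$ of subsets of $B_{3M}$, define
\[
\mathsf F_\sD(\Gamma)=\min_{S\in\Gamma}|S|,\qquad
\frac1{\mathsf F_\sR(\Gamma)}=\inf\Big\{\sum_zw_z^2:\ w\ge0,\ \sum_{z\in S}w_z\ge1\text{ for all }S\in\Gamma\Big\}.
\]
Both functionals decrease with $\Gamma$, and are infinite on the empty family.

\begin{lemma}\label{l:coarse}
Let $\rho\in\{\sR,\sD\}$, $10\le M\le b$, $N=Mb$ and $0\le s\le b/4$. Then w.o.p.
\[
\la^{-C}a(b)\,\mathsf F_\rho(\Gamma(b,s))\le\rho(B_{N+s},B_{2N-s}^c)\le\la^Ca(b)\,\mathsf F_\rho(\Gamma(b,s)).
\]
\end{lemma}
\begin{proof}
Assume that Propositions \ref{p:up}(b) and \ref{p:low} hold for all the boxes $B(bz,b)\supset Q_z^s$.

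\step{Lower bound.} Given a crossing path, let $S$ index the cubes $Q_z^s$ that it meets. Then $S\in\Gamma(b,s)$, and the path crosses the annulus around $B(bz,b)$ for every $z\in S$. These annuli have bounded overlap, which gives the bound for $\sD$.

For $\sR$, let $g_z$ be cutoff functions for these annuli, with energies at most $\la^C/a(b)$. Let $w$ be admissible in the definition of $\mathsf F_\sR$, and give the edge $e$ the length $\sum_zw_z|\nabla g_z(e)|$. Every crossing path then has length at least $1$. The conductance is at most the sum of the squared lengths, which is at most $\la^C\sum_zw_z^2/a(b)$.

\step{Upper bound.} Let $S\in\Gamma(b,s)$. Each edge of the corresponding path lies in a piece of $B(bz,b)$ for some $z\in S$. Adding up the diameters of these pieces gives the bound for $\sD$.

For $\sR$, let $f$ be the unit voltage across the annulus. Let $w_z$ be the sum of the oscillations of $f$ on the pieces of $B(bz,b)$. The ranges of $f$ on the pieces along the path span intervals that cover $[0,1]$, so $w$ is admissible. Also, $w_z^2$ is at most $\la^Ca(b)$ times the energy of $f$ in $B(bz,4b)$. Summing over $z$ finishes the proof.
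\end{proof}

\begin{proof}[Proof of Proposition \ref{p:exp}]
By Lemma \ref{l:coarse} and Proposition \ref{p:low}, w.o.p.
\[
\mathsf F_\rho(\Gamma(b,b/4))\ge\la^{-C}a(Mb)/a(b).
\]
With probability at least $c$, a single loop joins $B_N$ to $B_{2N}^c$. So by Lemma \ref{l:coarse} and \eqref{chain}, with probability at least $c/2$,
\[
\mathsf F_\rho(\Gamma(b,0))\le\la^Ca(Mb)/a(b).
\]
Apply Proposition \ref{p:mesh}, in both directions, to the increasing sets $\{\mathsf F_\rho\le x\}$. For $f(j)=\log a(2^j)$ we obtain
\begin{equation}\label{add}
\big|[f(j+i)-f(j)]-[f(j'+i)-f(j')]\big|\le C\log j'
\end{equation}
whenever $j'\ge j\ge j_0$ and $0\le i\le\eta j$. The cases $i\le3$ follow from \eqref{doub}.

Choose $k_0$ with $2^{k_0}\ge\max\{j_0,1/\eta\}$, and put
\[
\Delta_k=f(2^{k+k_0}+2^k)-f(2^{k+k_0}).
\]
By \eqref{add}, the increment of $f$ over an interval of length $2^k$ starting at any $j'\ge2^{k+k_0}$ equals $\Delta_k+O(\log j')$. In particular $\Delta_{k+1}=2\Delta_k+O(k+1)$. So $2^{-k}\Delta_k$ converges to a limit $\alpha$, and $\Delta_k=\alpha2^k+O(k+1)$.

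Any large $j$ can be reached from $2^{k_0}$ by $O(\log j)$ such increments, always taking the longest one that does not overshoot. Hence $f(j)=\alpha j+O((\log j)^2)$. Monotonicity of $a$ extends this to all scales.
\end{proof}

\section{The spectral dimension: Proof of Theorem \ref{main}}\label{s:rw}
By \cite[Theorem 3]{W25}, $\P_{\rm IIC}$ is the law of a loop soup, reweighted by the square root of its local time at $0$, together with an independent excursion from $0$ to infinity. Adding to an unweighted soup the part of $X$ before its last visit to $0$ also only changes the density of that local time. So $\P_{\rm IIC}$ is equivalent to the law $\P'$ of the occupation field of $\cL\cup X$, where $X$ starts at $0$ and runs forever. It suffices to work under $\P'$.

Decompose $X$ at its last visit to $B_{2n}$ and apply \eqref{dynkin}. For every event $\mathsf E$ determined by the edges in $B_n$, this gives
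\begin{equation}\label{transfer}
\P'(\mathsf E)=\sum_ve_{B_{2n}}(v)\,\E[\xi_0\xi_v\1_{0\ar v}\1_{\mathsf E}]\lesssim n\,\P(\mathsf E)^{1/2}.
\end{equation}
Let $\cG_n$ be the component of $0$ in $\cG\cap B_n$.

\begin{lemma}\label{l:iic}
Almost surely, for $\rho\in\{\sR,\sD\}$ and all large $n$, both $\rho(0,\partial B_n)$ and the $\rho_\cG$-diameter of $\cG_n$ lie between $\la^{-C}a(n)$ and $\la^Ca(n)$. Moreover $|\cG_n|=n^{5/2+o(1)}$.
\end{lemma}
\begin{proof}
By \eqref{transfer}, Propositions \ref{p:up}(b) and \ref{p:low} hold w.o.p.\ under $\P'$. The set $\cG_n$ lies in a single piece and reaches $\partial B_n$. The first claim follows from \eqref{doub} and the Borel--Cantelli lemma.

A vertex $y$ belongs to $\cG$ only if its cluster in $\cL$ comes within distance $1$ of $X$. Since $P(\dist(y,X)\le s)\lesssim(1+s)/|y|$, the one-arm bound gives $\P'(y\in\cG)\lesssim|y|^{-1/2}$. So $\E'|\cG_n|\lesssim n^{5/2}$. Markov's inequality along dyadic $n$ gives the upper bound on the volume.

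For the lower bound, fix $\e>0$. By Lemma \ref{l:reg}(a) and \eqref{transfer}, there is $\e'>0$ such that almost surely, for all large $n$, some scale in $[n^{1-\e},n/2]$ is $\e'$-regular at $0$. Then $|\cG_n|\ge\e'n^{5(1-\e)/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Lemma \ref{l:iic} and Proposition \ref{p:exp}. The bounds on the exponents follow from $\la^{-C}n^{1/2}\le a(n)\le n^2$, from $\sR\le\sD$, and from $\sD(0,\partial B_n)\ge n$.

The remaining assertions follow by the standard electrical arguments of \cite{BJKS,KM}, which we recall. Put $d_w=5/2+\zeta$ and $R_n=\sR(0,B_n^c)=n^{\zeta+o(1)}$.

\step{Step 1. Mean exit times.} Let $g_n$ be the Green function of $\cG$ killed outside $B_n$. For $y,z\in\cG_n$ we have $g_n(y,z)\le\sR(y,B_n^c)\le n^{\zeta+o(1)}$. Hence $\max_{y\in\cG_n}E_yT_n\le n^{d_w+o(1)}$.

For $y\in\cG_{n^{1-\e}}$ we have
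\[
|g_n(0,0)-g_n(0,y)|^2\le\sR(0,y)R_n=o(R_n^2).
\]
So $g_n(0,y)\ge R_n/2$ for such $y$, and $ET_n=n^{d_w+o(1)}$. For large $r$, the intrinsic ball of radius $r$ lies between $\cG_{r^{1/\beta-\e}}$ and $\cG_{r^{1/\beta+\e}}$. This gives the claim about $E\tau_r$.

\step{Step 2. Return probability.} Let $f(y)=(p_{2t}(0,y)+p_{2t+1}(0,y))/\deg y$. By the spectral theorem, its energy is at most $f(0)/t$. Some $y\in\cG_n$ has $f(y)\le2/|\cG_n|$. Therefore
\[
f(0)\le\frac4{|\cG_n|}+\frac{\sR(0,y)}t .
\]
Taking $n=t^{1/d_w}$ gives $p_{2t}(0,0)\le t^{-5/(2d_w)+o(1)}$.

For $t\le n^{d_w-\e}$, Step 1 gives
\[
P(T_n>t)\ge\frac{ET_n-t}{\max_yE_yT_n}=n^{-o(1)}.
\]
By the Cauchy--Schwarz inequality, $p_{2t}(0,0)\gtrsim P(T_n>t)^2/|\cG_n|$. This is the matching lower bound.

\step{Step 3. Almost sure statements.} We apply the Borel--Cantelli lemma along dyadic $n$. Markov's inequality gives $T_n\le n^{d_w+o(1)}$.

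The number of visits to $0$ before $T_n$ is geometric, with mean of order $R_n$. By Step 2, the mean number of visits up to time $n^{(1-\e)d_w}$ is at most $n^{(1-\e)\zeta+o(1)}$. So $P(T_n\le n^{(1-\e)d_w})\le n^{-\e\zeta/2+o(1)}$, and $T_n=n^{d_w+o(1)}$ almost surely.

Finally, a vertex $y\in\cG_{n^{1-\e}}$ is missed before $T_n$ with probability at most $\sR(0,y)/R_n\le n^{-\e\zeta+o(1)}$. So almost surely, for large dyadic $n$, half of $\cG_{n^{1-\e}}$ is visited before $T_n$. The range before $T_n$ is also contained in $\cG_n$. It therefore has size $n^{5/2+o(1)}$, which gives the last limit.
\end{proof}

\section{Appendix}
\begin{lemma}\label{l:hom}
Let the networks $c,c'$ differ only in the cube with corner $y$. If $h,h'\ge0$ are harmonic in $B(y,9\ell)$ for $c$ and $c'$ respectively, then \eqref{hom} holds.
\end{lemma}
\begin{proof}
Write $G,G'$ for the two Green functions.

\step{Step 1. Reduction to Green functions.} Let $\tilde h$ equal $h$ on $B(y,4\ell)$, vanish on and outside $\partial B(y,5\ell)$, and be harmonic in between. Then $\tilde h=G\nu$, where $\nu$ is positive on $\partial B(y,4\ell)$, negative on $\partial B(y,5\ell)$, and has total mass zero. Evaluating at $y$ shows that $\|\nu\|_1\lesssim\ell h(y)$. Define $\nu'$ from $h'$ in the same way. Then
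\[
\fB(h,h')=\fB(G\nu,G'\nu')=\langle\nu,(G'-G)\nu'\rangle .
\]
It remains to show that $|G-G'|(u,v)\lesssim\ell^{-1-c_1}$ for $u,v$ at distance between $4\ell$ and $5\ell$ from $y$.

The difference $G-G'$ is harmonic in each variable outside $B(y,\ell+1)$. By the maximum principle it is $O(1/\ell)$ when both variables are outside $B(y,3\ell)$. By H\"older continuity, we may replace $u$ and $v$ by smooth probability densities $f_u,f_v$ of width $\delta\ell$, at a cost $O(\delta^c/\ell)$.

To place these densities on a network, let $\pi(x)=2\lfloor x/2\rfloor$ in coarse cubes and $\pi(x)=x$ elsewhere, and push them forward by $\pi$. The maps for $c$ and $c'$ agree on their supports. We claim that on every network, for $f=f_u\pm f_v$,
\begin{equation}\label{quad}
\langle\pi f,G\,\pi f\rangle=\langle f,G_{\Z^3}f\rangle+O(\delta^{-C}\ell^{-2}).
\end{equation}
The lemma then follows by polarization, with $\delta$ a small negative power of $\ell$.

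\step{Step 2. Proof of \eqref{quad}.} Let $\Phi=G_{\Z^3}f$. Its $k$-th differences are $O(\delta^{-C}(\ell+|x-y|)^{-1-k})$ for $k\le2$. Hence each of the following is $O(\delta^{-C}\ell^{-2})$:
\begin{itemize}
\item the sum of $|\nabla\Phi|^2$ over the vertices within bounded distance of the faces of the cubes;
\item the sum over all vertices of $|\nabla\Phi||\nabla^2\Phi|$, also with the two factors evaluated a bounded distance apart;
\item the difference $\langle\pi f-f,\Phi\rangle$.
\end{itemize}
In a $2\times2\times2$ cell of a coarse cube, two edges of conductance $4$ replace eight unit edges in each direction. So $\cE_c(\Phi,\Phi)=\langle f,\Phi\rangle+O(\delta^{-C}\ell^{-2})$. The variational inequality
\[
\langle\pi f,G\,\pi f\rangle\ge2\langle\pi f,\Phi\rangle-\cE_c(\Phi,\Phi)
\]
gives the lower bound in \eqref{quad}.

For the upper bound, route the current $\nabla\Phi$ of each edge $\{x,x'\}$ of $\Z^3$ along a shortest path in the network from $\pi(x)$ to $\pi(x')$. The resulting flow has divergence $\pi f$. Away from the faces, it is unchanged in fine cubes. In coarse cubes, each edge carries the sum of four parallel currents $I$, which are equal up to second differences of $\Phi$. The two edges of a cell then dissipate $2(4I)^2/4=8I^2$, as do the eight edges that they replace. The total energy is therefore $\langle f,\Phi\rangle+O(\delta^{-C}\ell^{-2})$, and Thomson's principle completes the proof.
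\end{proof}

\end{document}
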